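\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Fractal free boundaries]{Fractal free boundaries for fully nonlinear two-phase problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In high dimension $n$ we construct a two-phase Dirichlet problem, governed by a uniformly elliptic operator $\cF(D^2u)$, whose only viscosity solution has a free boundary of Hausdorff dimension arbitrarily close to $n$. Hence, without concavity, solutions whose free boundary has locally finite $(n-1)$-dimensional measure need not exist. This answers a question of De Silva, Ferrari and Salsa in the negative.
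\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the existence theory for the problem
\begin{equation}\label{fb}
\begin{cases}
\cF(D^2u)=f & \text{in }\Omega^+(u)\cup\Omega^-(u),\\
(u_\nu^+)^2-(u_\nu^-)^2=1 & \text{on }F(u):=\p\Omega^+(u)\cap\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^n$, $\Omega^+(u)=\{u>0\}$ and $\Omega^-(u)=\{u\le0\}^\circ$. The operator satisfies $\cF(0)=0$ and is uniformly elliptic:
$$\lambda\|M'\|\le\cF(M+M')-\cF(M)\le\Lambda\|M'\|\qquad\text{whenever }M'\ge0.$$

For the Laplacian and $f=0$, Caffarelli's theory has three parts. The first two \cite{C1,C2} show that Lipschitz or flat free boundaries are $C^{1,\gamma}$. The third \cite{C3} produces, by Perron's method, a Lipschitz solution whose free boundary has locally finite $\mathcal H^{n-1}$ measure and is flat at $\mathcal H^{n-1}$-almost every point. Together they solve the Dirichlet problem classically up to a negligible set.

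The first two parts do not depend on the structure of the operator. They were extended to concave operators by Wang \cite{W1,W2}. Concavity was removed by Feldman \cite{F} for Lipschitz free boundaries, and De Silva, Ferrari and Salsa \cite{DFS2} proved that flat free boundaries of Lipschitz solutions to \eqref{fb} are $C^{1,\gamma}$ for every $\cF$ and bounded $f$.

The third part is known for linear operators with a right hand side \cite{DFS3}. For \emph{concave} operators, homogeneous of degree one, it is due to Wang \cite{W3} when $f=0$ and to Salsa, Tulone and Verzini \cite{STV} in general; see the survey \cite{FLS}. Whether Lipschitz solutions with these measure theoretic properties exist for a general $\cF$ was posed as an open problem in \cite[Section 1]{DFS2}. We show that they need not exist.

\begin{thm}[A unique solution with fractal free boundary]\label{main}
Let $n\ge400$ and $n-1<s<n$. There exist a uniformly elliptic operator $\cF$, positively homogeneous of degree one, and Lipschitz functions $f,u$ on $\overline B_1$ with the following properties.
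\begin{enumerate}
\item $u$ is a viscosity solution to \eqref{fb} in $B_1$, and no other viscosity solution in $C(\overline B_1)$ has the same values on $\p B_1$.
\item $u$ is comparable to $\dist(\cdot,F(u))$ in $\Omega^+(u)$, locally in $B_1$.
\item $F(u)$ is the disjoint union of a smooth hypersurface and a compact set $K\subset B_{1/2}$ with $\dim_{\mathcal H}K>s$. The hypersurface has infinite area in every neighborhood of every point of $K$.
\end{enumerate}
\end{thm}

In particular $\Omega^+(u)$ does not have locally finite perimeter, and the singular part of $F(u)$ has larger dimension than the regular part. By uniqueness, no other method of construction can produce a better solution.

The right hand side is not the cause. It only allows us to prescribe negative boundary values away from the positive phase, which excludes the solution without free boundary that exists for nonnegative data.

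\begin{thm}[The minimal solution, no right hand side]\label{main2}
For $\cF$ and $u$ as in Theorem \ref{main}, $u^+$ is a viscosity solution to \eqref{fb} with $f=0$. It lies below every viscosity supersolution in $C(\overline B_1)$ with the same boundary values.
\end{thm}

The known upper bounds on the area of a free boundary rest on integration by parts. A concave operator has a linear majorant, so that $u^+$ is a subsolution to an equation with constant coefficients. For variational problems there are much finer results, such as those of Kriventsov and Weiss \cite{KW} for critical points and of De Rosa, Neumayer and Yu \cite{DNY} for quasilinear functionals. In the other direction, David and Mayboroda \cite{DM} found operators whose Green function is comparable to the distance from a Cantor set, using coefficients that oscillate in $x$ at every scale. Our equation is invariant under translations and dilations, so the solution has to generate the small scales by itself.

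Here is the idea. The positive phase is a thin tube around a submanifold $S$ of high codimension which accumulates on $K$. The manifold is saddle shaped in every normal direction. The Hessian of $u$ is very negative across $S$, so it detects the tangent plane of $S$. We arrange that this plane determines the whole local picture up to a homothety. Hessians belonging to different local pictures then have an indefinite difference, and only an explicit computation near the diagonal remains. The same computation covers two families of barriers, which sweep onto $u$ from either side and give uniqueness.

Several ingredients come from elsewhere. Defining an operator from a set of Hessians with indefinite differences is the method of Nadirashvili and Vl\u adu\c t \cite{NV}. Our saddle cones are of the type studied by Lawson and Osserman \cite{LO}. The use of the squared distance in high codimension follows Ambrosio and Soner \cite{AS}. The label that records the ancestry of a piece of $S$ is the device of the Smale--Williams solenoid. For minimal hypersurfaces, Simon \cite{S} prescribed a singular set by designing the ambient metric.

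Section 2 contains definitions and two general lemmas. We construct $S$ in Section 3, the solution and the barriers in Section 4, and the operator in Section 5. Section 6 proves the theorems.

We have not tried to optimize the dimension. The operator is only Lipschitz continuous, and its ellipticity constants depend on $s$. The existence question in low dimensions, or for a given operator such as Pucci's maximal operator, is not settled here.

\section{Preliminaries}

We use the notion of solution of \cite{DFS1}. A \emph{test function} at $x_0$ is a continuous function $w$, defined near $x_0$, which vanishes on a $C^2$ hypersurface through $x_0$, is positive on one side and nonpositive on the other, and is $C^2$ up to the hypersurface on each side. The case $w^-\equiv0$ is allowed.

\begin{defn}
A continuous function $v$ is a viscosity supersolution (resp.\ subsolution) to \eqref{fb} if $\cF(D^2v)\le f$ (resp.\ $\ge f$) in $\Omega^+(v)\cup\Omega^-(v)$ in the viscosity sense, and every test function touching $v$ from below (resp.\ above) at $x_0\in F(v)$ satisfies $(w_\nu^+)^2-(w_\nu^-)^2\le1$ (resp.\ $\ge1$) at $x_0$. It is a solution if it is both.
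\end{defn}

\begin{lem}\label{touch}
Let $f$ be bounded, let $w$ be $C^2$ near $x_0$, and let $w(x_0)=v(x_0)=0$.
\begin{enumerate}
\item[(a)] If $v$ is a supersolution and $v\ge w^+$ near $x_0$, then $|\nabla w(x_0)|\le1$.
\item[(b)] If $v$ is a subsolution, $x_0\in F(v)$, $v\le w^+$ near $x_0$, and $D^2w(x_0)$ has a negative eigenvalue, then $|\nabla w(x_0)|\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\nabla w(x_0)\ne0$ then $w^+$ is a test function. It remains to exclude $\nabla w(x_0)=0$ in (b). In that case, for small $\ell$, we have $v\le C\ell^2$ in $B_{3\ell}(x_0)$ and $v\le0$ in a ball $B_{c\ell}(x_1)$ with $|x_1-x_0|=\ell$. Let $\ell'=\dist(x_1,\Omega^+(v))\in[c\ell,\ell]$. For $j$ and $C'$ large, independent of $\ell$, comparison gives
$$v\le C'\ell^2\big(1-(\ell'/|x-x_1|)^j\big)\qquad\text{for }\ell'\le|x-x_1|\le2\ell'.$$
The positive part of this function touches $v$ from above at a free boundary point with slope $O(\ell)$, which is impossible.
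\end{proof}

The next lemma is a one-sided form of the extension argument in \cite{NV}. We write $\lambda_{\max}$ for the largest eigenvalue and $a\cdot M=\tr(aM)$.

\begin{lem}\label{extension}
Let $\mathcal A,\mathcal A'$ be nonempty sets of pairs $(M,e)$, with $M$ symmetric and $e\ge0$. Assume that for some $c>0$
$$\lambda_{\max}(M-\theta M')\ge c\big(\|M-\theta M'\|+e+\theta e'\big)$$
for all $(M,e)\in\mathcal A$, $(M',e')\in\mathcal A'$ and $\theta\ge0$. Then there is a uniformly elliptic $\cF$ with $\lambda=1$, positively homogeneous of degree one, such that $\cF(M)\ge e$ on $\mathcal A$ and $\cF(M')\le-e'$ on $\mathcal A'$.
\end{lem}

\begin{proof}
The operator $\mathcal L=\tr+(n/c)\lambda_{\max}$ is uniformly elliptic with $\lambda=1$, and $\mathcal L(M-\theta M')\ge e+\theta e'$. Set
$$\cF(M)=\inf\{\mathcal L(M-\theta M')-\theta e':\ \theta\ge0,\ (M',e')\in\mathcal A'\}.$$
The two inequalities are immediate. Thus $\cF$ is finite at one point, hence everywhere, and it inherits ellipticity and homogeneity from $\mathcal L$.
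\end{proof}

Finally we fix a quadratic map. Let $m=\lfloor(n-10)/18\rfloor\ge21$, $d=9m$ and $k=d+1$. Then
$$n\ge2k+8,\qquad n-d\le9m+27\le m(m+1)/2-1.$$
Choose an injective linear map $e\mapsto P_e$ from $\R^{n-d}$ into the trace-free symmetric $m\times m$ matrices. Define $P:\R^d=(\R^m)^9\to\R^{n-d}$ by $e\cdot P(y)=\sum_{i=1}^9P_ey^i\cdot y^i$. With $\lambda_e=\lambda_{\max}(P_e)\ge c|e|$ we have
\begin{equation}\label{P}
\max_{y\in V,\ |y|=1}e\cdot P(y)=\lambda_e\qquad\text{for every subspace $V\subset\R^d$ of codimension $\le8$.}
\end{equation}

\section{A self-similar saddle manifold}

\subsection{The leaves}
Set $Z(y,\rho)=(y,P(y)/\rho)\in\R^n$ for $\rho>0$ and $|y|\le\rho$. Fix a smooth, even, convex function $\Upsilon$ with $\Upsilon(0)=1$, $\Upsilon''(0)>0$ and $\Upsilon(t)=t$ for $t\ge3$. Let
$$\rho_h(y)=h\,\Upsilon(|y|/h)\quad(h>0),\qquad\rho_0(y)=|y|,\qquad Z_h(y)=Z(y,\rho_h(y)).$$
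Then $\rho_h\ge\max\{h,|y|\}$ and $|\nabla\rho_h|\le1$. Where $\rho_h(y)=1$, the restriction of $D^2\rho_h$ to $y^\perp$ is $\mu_0I$, with $\mu_0\ge c_1>0$ and $\mu_0|y|^2\le1$.

\begin{lem}\label{leaf}
There is $c_0>0$ with the following property. Let $\rho_h(y)=1$, and let $X$ be a map whose first and second derivatives at $y$ are sufficiently close to those of $Z_h$. Let $V\subset y^\perp$ have codimension at most $8$ in $\R^d$. Then the convex set of vectors
$$\alpha\cdot D^2X(y)+\p_bX(y),$$
where $\alpha$ is symmetric with range $V$, $\alpha\ge c_0I$ on $V$, $\tr\alpha=1$ and $|b|\le c_1/3$, contains $B_{c_0}$. The constant $c_0$ and the required closeness depend only on $P$ and $\Upsilon$.
\end{lem}

\begin{proof}
It suffices to bound the support function from below when $X=Z_h$. For a unit vector $v\in V$ we have $\p_v^2Z_h=(0,2P(v)-\mu_0P(y))$. By \eqref{P}, given $e=(e',e'')$ we can choose $v$ with $e\cdot\p_v^2Z_h\ge\lambda_{e''}$. For $c_0$ small some admissible $\alpha$ therefore contributes at least $c|e''|$. Moreover $\p_bZ_h=(b,Lb)$ with $L$ bounded, so some $b$ contributes $c|e'+L^Te''|$. The sum is at least $c|e|$.
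\end{proof}

\subsection{The Cantor set}
The range $\mathcal Z$ of $Z$ lies in a cone $\{(y,x''):|x''|\le C|y|\}$. Let $q$ be a large multiple of $e_n$ and $Q_j=q+[-j,j]^n$, so that this cone misses the convex cone $\mathcal C=\{tx:t>0,\ x\in Q_2\}$. We work in $B=B_1(q)$ instead of $B_1$. Fix a large constant $R$, depending only on $P$ and $\Upsilon$.

\begin{lem}\label{paths}
There are $N\in\mathbb N$ and $r\in(0,1/3)$ with $Nr^s>1$, points $c_i\in10r\Z^n$, and smooth paths $\mathbf c_i:(0,\infty)\to\R^n$, $1\le i\le N$, such that, with $T_ix=c_i+rx$:
\begin{enumerate}
\item[(a)] $\mathbf c_i(\rho)=0$ for $\rho\ge R/2$, $\mathbf c_i(\rho)=c_i$ for $\rho\le3rR$, and $|\mathbf c_i'|+\rho|\mathbf c_i''|\le C/R$ with $C$ depending only on $P$;
\item[(b)] the balls $T_i(B_{2R^2})$ are disjoint and contained in $B_{1/2}(q)$;
\item[(c)] no cube $T_j(Q_2)$ contains a point $\mathbf c_i(\rho)+Z(y,\rho)$ with $|y|\le\rho$.
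\end{enumerate}
\end{lem}

\begin{proof}
Let $r=\delta_12^{-J}$, with $\delta_1$ small and then $J$ large. For each $b\in2^{2-J}\Z^n\cap B_{1/4}(q)$ choose $c_b$ uniformly at random in $10r\Z^n\cap(b+2^{-J}Q_1)$, independently for different $b$. Put
$$b^{-1}=0,\qquad b^j=2^{-j}\lfloor2^jb\rfloor\quad(0\le j\le J),\qquad b^{J+1}=c_b.$$
Let $0\le\chi\le1$ be smooth, equal to $1$ on $(0,1/4]$ and to $0$ on $[1/2,\infty)$, and set
$$\mathbf c_b(\rho)=\sum_{j=0}^{J+1}\chi(2^j\rho/R)(b^j-b^{j-1}).$$
Then (a) and (b) hold, since the $c_b$ are $2^{-J}$-separated.

In (c), the points with $\rho\ge R/2$ lie in $\mathcal Z$ and miss $Q_2$. Let $\Sigma$ be the set of points with $\rho\le R/2$. For $0\le j\le J$, its part with $2^j\rho/R\in[1/4,1/2]$ consists of at most $C2^{nj}$ pieces, one for each value of $b^j$. Each piece is the image of a bounded subset of $\R^{d+1}$ under a map with Lipschitz constant $C2^{-j}$. The part with $\rho\le R2^{-J-2}$ consists of one \emph{last piece} for each $b$, of the same kind with $j=J$. Hence the $Cr$-neighborhood $U$ of $\Sigma$ satisfies
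$$|U|\le C\sum_{j\le J}2^{nj}\,2^{-j(d+1)}r^{n-d-1}\le C\delta_1,$$
with $C$ independent of $J$ and $\delta_1$.

The cube $T_b(Q_2)$ misses the last piece of $b$. Indeed, on that piece,
$$c_b+rx-\mathbf c_b(\rho)=(1-\chi)(c_b-b)+rx\in\mathcal C\qquad(x\in Q_2).$$
All other pieces are independent of $c_b$. So the probability that $T_b(Q_2)$ meets $\Sigma$ is at most $C2^{nJ}\,\mathbb E|U\cap(b+2^{-J}Q_2)|$. Summing over $b$, the expected number of such $b$ is at most $C\delta_12^{nJ}$. Fix $\delta_1$ small and a favorable outcome, and discard these $b$ together with their paths. There remain $N\ge c2^{nJ}$ indices, and $Nr^s>1$ for $J$ large.
\end{proof}

Let $K\subset B_{1/2}(q)$ be the attractor of $T_1,\dots,T_N$. By (b),
$$\dim_{\mathcal H}K=\frac{\log N}{\log(1/r)}>s.$$

\subsection{The manifold}
Divide $[-1,1]$ into $N$ equal intervals, and let $l_i$ be the increasing affine map of $[-4,4]$ onto the $i$-th one. Choose a continuous $h:\R\to[0,\infty)$, smooth and positive off the Cantor set generated by the $l_i$, such that $h>R/2$ at the division points and
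$$h(\tau)=R|\tau|\quad(|\tau|\ge1),\qquad h(l_i\tau)=rh(\tau)\quad(|\tau|\le3).$$
It suffices to prescribe $h$ outside $\bigcup_il_i(-1,1)$ and iterate. Define $\mathbf c(\tau,\rho)=0$ if $|\tau|\ge1$ or $\rho\ge R/2$, and recursively
$$\mathbf c(l_i\tau,\rho)=\mathbf c_i(\rho)+r\,\mathbf c(\tau,\rho/r)\qquad(|\tau|<4).$$
For $\bar y=(\tau,y)\in\R^k$ put $\rho(\bar y)=\rho_{h(\tau)}(y)$ and
$$X_0(\bar y)=\mathbf c(\tau,\rho(\bar y))+Z(y,\rho(\bar y)).$$
Both functions are smooth on $\{\rho>0\}$. Indeed $\rho=|y|$ where $|y|\ge3h$, and $\rho>R/2$ near the division points. With $s_i(\tau,y)=(l_i\tau,ry)$ we have
$$\rho\circ s_i=r\rho,\qquad X_0\circ s_i=T_i\circ X_0\qquad\text{on }\{0<\rho<3R\}.$$
For a word $I=(i_1,\dots,i_j)$ write $s_I=s_{i_1}\cdots s_{i_j}$ and $T_I=T_{i_1}\cdots T_{i_j}$. We also write, in the \emph{reverse} order, $l_I=l_{i_j}\cdots l_{i_1}$. Let
$$\cV=\{\rho<3R\}\setminus\bigcup_is_i\{\rho\le R\},\qquad\cV_0=\{\rho\le2R\}\setminus\bigcup_is_i\{\rho<2R\}.$$
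Then $\cV_0$ is a compact subset of the open set $\cV$, and $\{0<\rho\le2R\}=\bigcup_Is_I\cV_0$. Every point of $X_0(\cV)$ has the form in Lemma \ref{paths}(c). Thus
\begin{equation}\label{avoid}
\dist(X_0(\cV_0),K)>0.
\end{equation}

The map $X_0$ is far from being an immersion. We perturb it in a way that also records the word $I$. Let $\cM$ be the $(k+1)$-manifold obtained from $\cV\times(-2,2)$ by the identifications
$$(s_i\bar y,\kappa)\sim(\bar y,l_i\kappa),\qquad R<\rho(\bar y)<3R.$$
The intervals $l_i(-2,2)$ are disjoint and the relation has closed graph, so $\cM$ is a Hausdorff manifold. Fix a Riemannian metric on it, and let $\cM_0$ be the compact image of $\cV_0\times[-1,1]$. For $\xi\in C^\infty(\cM;\R^n)$ set
$$X^\kappa(\bar y)=X_0(\bar y)+\rho(\bar y)\,\xi[\bar y,\kappa],\qquad X(s_I\bar y)=T_IX^{l_I0}(\bar y)\qquad(\bar y\in\cV).$$
Since $X^\kappa\circ s_i=T_i\circ X^{l_i\kappa}$ on the overlaps, $X$ is well defined and smooth. We put
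$$S=X(\{0<\rho\le2R\}),$$
and we call $p=[\bar y,l_I0]\in\cM_0$ the \emph{type} of the point $X(s_I\bar y)$, $\bar y\in\cV_0$.

We take $\xi$ small in $C^2(\cM_0)$. Then \eqref{avoid} holds for all $X^\kappa$, $|\kappa|\le1$, and the boundary $X(\{\rho=2R\})$ lies outside $Q_2$. By Lemma \ref{paths}(a), since $R$ is large, Lemma \ref{leaf} applies after scaling at every point of every \emph{leaf} $y\mapsto X^\kappa(\tau,y)$.

For $p=[\bar y,\kappa]$ let $Y_p$ be the tangent space of the leaf. Let $\Pi_p$ be the orthogonal projection onto the orthogonal complement of the range of $DX^\kappa(\bar y)$.

\begin{lem}\label{generic}
The perturbation $\xi$ can be chosen so that:
\begin{enumerate}
\item[(a)] each $X^\kappa$, $|\kappa|\le1$, is an immersion on $\cV_0$, and $X$ is an embedding. Moreover $\dist(X,K)\sim\rho$, and away from its boundary $S$ has a tubular neighborhood of radius $c\rho$;
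\item[(b)] for all $p,p'\in\cM_0$, the restriction of $\Pi_{p'}$ to $Y_p$ has at least $16$ singular values $\ge c\dist(p,p')$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{avoid} and Lemma \ref{paths}(b), the piece $X(s_I\cV_0)$ lies in $T_I(B_{R^2})$, at distance $\sim r^{|I|}$ from $K$. Hence two pieces are separated by a fixed multiple of the larger of their scales, unless one word extends the other by at most $j_0$ letters. Here $j_0$ is independent of small $\xi$.

We exclude the following four coincidences by Thom's jet and multijet transversality theorems \cite[Chapter II]{GG}. In each case the quantity involved depends submersively on $\xi$, and the excluded set is a finite union of manifolds whose codimension exceeds the number of parameters. So each coincidence is absent for a residual set of $\xi$.

(1) $DX^\kappa(\bar y)$ is not injective. The codimension is $n-k+1>k+1$.

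(2) $X^\kappa(\bar y)=T_IX^{l_I\kappa}(\bar y')$, with $|I|\le j_0$ and $\bar y\ne s_I\bar y'$. The codimension is $n>2k+1$. If $[\bar y,\kappa]=[\bar y',l_I\kappa]$, the identifications and $\bar y\ne s_I\bar y'$ force $\rho(\bar y)\ne r^{|I|}\rho(\bar y')$. Thus the dependence on $\xi$ is submersive in this case too.

(3) $p\ne p'$ and $\Pi_{p'}|_{Y_p}$ has rank at most $15$. The codimension is
$$(d-15)(n-k-15)>2k+2.$$

(4) For some direction $w$ in the variables $(\bar y,\kappa)$, the map $v\mapsto\Pi_p\,\p_w\p_vX^\kappa$, $v\in\R^d$, has rank at most $15$. The codimension is as in (3), and there are $2k+1$ parameters.

The absence of (1) and (2) gives (a), with uniform constants by compactness in $\kappa$. As $p'$ and $p$ coalesce, every limit of $\Pi_{p'}|_{Y_p}/\dist(p,p')$ has the rank of a map in (4). So the absence of (3) and (4) gives (b).
\end{proof}

From now on $S$ is fixed, and $c,C$ denote positive constants depending only on this construction. Let $\cW$ be a smaller tubular neighborhood of $S$ in $Q_2$, of radius $c\rho$, with nearest point projection $\pi$. We extend $\rho$ and the first coordinate $y_1$ of $y$ from $S$ to $\cW$ by composing with $\pi$, and we set $\Theta=\dist(\cdot,S)^2$ in $\cW$. Using a Whitney partition of unity, we extend $\rho$ and $\Theta$ smoothly to $Q_2\setminus K$ so that
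$$\rho\sim\dist(\cdot,K),\qquad\Theta\sim\rho^2\ \text{ outside }\cW,\qquad\rho|D^j\rho|+|D^j\Theta|\le C_j\rho^{2-j}.$$

All pointwise estimates below are stated after a homothety which makes $\rho=1$ at the point considered. With this normalization, the germs of $S$ and $\rho$ at a point of $S$ depend only on its type $p$, and depend smoothly on it. In particular this is true of
$$\mathcal H_p=D^2\rho,\qquad A^p_z(v,v')=z\cdot\mathrm{II}(v^\top,v'^\top)\quad(z,v,v'\in\R^n),$$
where $\mathrm{II}$ is the second fundamental form of $S$.

\begin{lem}\label{certificate}
Consider a point of $S$ of type $p$, and a subspace $E\subset\R^n$ of codimension at most $7$. There are a subspace $V\subset Y_p\cap E$, of codimension at most $8$ in $Y_p$, and a symmetric matrix $a$ with range $V$ and $cI\le a\le CI$ on $V$, such that
$$a\cdot A^p_z=0,\qquad\lambda_{\max}(A^p_z|_V)\ge c|\Pi_pz|,\qquad a\cdot D^2(\rho+\ell y_1)\ge c$$
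for all $z\in\R^n$ and $|\ell|\le1/2$.
\end{lem}

\begin{proof}
Apply Lemma \ref{leaf} to the subspace $\{v\in y^\perp:\p_vX\in E\}$, and let $V$ be its image under $D_yX$. Choose $\alpha,b$ with $\alpha\cdot D_y^2X+\p_bX=0$, and put $a=\sum\alpha_{ij}\,\p_iX\otimes\p_jX$. The normal component of this identity gives $a\cdot A^p_z=0$. The second assertion follows by evaluating the support function in Lemma \ref{leaf} at $\Pi_pz$. Finally, for $g=\rho+\ell y_1$, the chain rule gives
$$a\cdot D^2g=\alpha\cdot D_y^2(g\circ X)+\p_b(g\circ X)\ge c_1-\tfrac32\cdot\tfrac{c_1}3=\tfrac{c_1}2.$$
\end{proof}

We also need an exhaustion of the complement of $K$ which is convex in all but one direction.

\begin{lem}\label{exhaustion}
There is a continuous function $\overline\psi$ on $Q_2\setminus K$ with $|\overline\psi-c_2\log\rho|\le C$, $c_2>0$, which is locally the maximum of finitely many smooth functions $\psi$. Each of them satisfies $|\nabla\psi|+|D^2\psi|\le C$, and $D^2\psi\ge cI$ on some coordinate hyperplane $e_j^\perp$. If we set $\overline\psi=-\infty$ on $K$, then for $x\in B\setminus K$ the component of $B\cap\{\overline\psi<\overline\psi(x)+1\}$ containing $x$ has diameter at most $C\rho(x)$.
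\end{lem}

\begin{proof}
Since $c_i\in10r\Z^n$, the projections of two cubes $T_i(Q_4)$ on the $j$-th axis are equal or disjoint. Let $g_j:\R\to[-2,0]$ be smooth, equal to $-2$ on the projections of the $T_i(Q_2)$ and to $0$ off those of the $T_i(Q_3)$. Set
$$\psi_0(x)=|x-q|^2+17n\max_jg_j(x_j),\qquad\psi_I=\psi_0\circ T_I^{-1}-17n|I|.$$
We consider $\psi_I$ only on $T_I(Q_4)\setminus\bigcup_iT_{Ii}(Q_2)^\circ$, where $\rho\sim r^{|I|}$. Since $|x-q|^2\le16n$ on $Q_4$, we have $\psi_I>\psi_{Ii}$ on $\p T_{Ii}(Q_4)$ and $\psi_I<\psi_{Ii}$ on $\p T_{Ii}(Q_2)$. So $\overline\psi=\max_I\psi_I$ is continuous and has the required local form. On $\p T_I(Q_4)$ we have $\overline\psi\ge-17n|I|$. Hence the component in the statement cannot leave the cube $T_I(Q_4)$ which contains $x$ and lies a fixed number of generations above the scale $\rho(x)$. If there is no such generation, then $\rho(x)\sim1$ and the claim is trivial.
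\end{proof}

In $\cW$ we shall also use
$$\underline\psi=\log(\rho+|y_1|/2)=\max_\pm\log(\rho\pm y_1/2).$$
We call the smooth functions $\psi$ in these two maxima \emph{branches}. A branch is \emph{active} where it attains the maximum. On $S$, the derivative $\p\rho/\p y_1$ has the sign of $y_1$. Therefore
\begin{equation}\label{active}
|\nabla\psi|\ge c\qquad\text{for an active branch of }\underline\psi.
\end{equation}

\section{The solution and the barriers}

We use three parameters, chosen in this order: $\beta$ large, $\gamma$ large, $\eps$ small. Constants $c_\beta,C_\beta$ may depend on $\beta$. Constants in $O(\cdot)$ may depend on $\beta$ and $\gamma$, but not on $\eps$. Let
$$G(\sigma)=\frac{1-e^{\beta(\sigma-1)}}{2\beta},\qquad\eta(\varphi)=\Big(\frac{(-\varphi-2)^+}{\eps}\Big)^3,\qquad\tilde\rho=\frac{\rho}{\sqrt{1+\eps^2|\nabla\rho|^2}}.$$
Given a function $\varphi(x)$, define
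\begin{equation}\label{U}
U[\varphi]=H\big(G(\sigma)-\eta(\varphi)\big),\qquad H=\eps\tilde\rho e^{\varphi},\quad\cR=\eps\rho e^{2\varphi},\quad\sigma=\frac{\Theta}{\cR^2}.
\end{equation}
Where it is nonnegative, $U[\varphi]$ is strictly increasing in $\varphi$. At such points $\sigma\le1$, $\eta\le1$ and $\varphi\ge-3$.

The positive part of our solution will be $U[0]^+$, which is positive in the tube $\{\Theta<\eps^2\rho^2\}$. For $t\ge0$ set
$$\underline w_t=U[-te^{-\gamma\underline\psi}]\quad\text{in }\cW,\qquad\overline w_t=U[te^{-\gamma\overline\psi}]\quad\text{in }Q_2\setminus K.$$
For $t>0$, the first function lives on a thinner tube, which $\eta$ closes off before it reaches $K$. The second lives on a thicker tube, which opens into a neighborhood of $K$.

Replacing $\underline\psi$ or $\overline\psi$ by one of its branches gives a $C^2$ function $w$, which we call a \emph{lower} or an \emph{upper barrier}. We say that $x\in\overline B\setminus K$ is \emph{admissible} for $w$ if $w(x)\ge0$ and $\varphi(x)\le\log(1/\eps)$. For every barrier,
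\begin{equation}\label{jets}
|\nabla\varphi|+|D^2\varphi|=O(|\varphi|).
\end{equation}

\begin{lem}\label{slope}
Let $x$ be admissible for $w$, with $w(x)=0$. If $t=0$ then $|\nabla w(x)|=1$. If $t>0$, then $|\nabla w(x)|<1$ for an upper barrier, and $|\nabla w(x)|>1$ for an active lower barrier.
\end{lem}

\begin{proof}
Suppose first that $\eta=0$. Then $\sigma=1$ and
$$|\nabla w|=e^{-\varphi}\,\frac{|\nabla\sqrt\Theta-\nabla\cR|}{\sqrt{1+\eps^2|\nabla\rho|^2}}.$$
If $\cR\le\sqrt\eps$, then $x\in\cW$, the vector $\nabla\sqrt\Theta$ is a unit vector orthogonal to $\nabla\rho$, and $\nabla\cR=\eps\nabla\rho+O(\sqrt\eps|\varphi|)$. So $|\nabla w|=e^{-\varphi}(1+O(\sqrt\eps|\varphi|))$, which gives all three claims. If $\cR>\sqrt\eps$, then $\varphi\ge\frac14\log(1/\eps)$ and $\cR=\sqrt\Theta\le C$. So $|\nabla w|=O(\varphi e^{-\varphi})<1$.

Now let $G(\sigma)=\eta>0$, so that $w$ is a lower barrier and $\varphi<-2$. The gradients of $\varphi$ and $\cR$ are tangent to $S$ at $\pi(x)$. If $G(\sigma)\le1/(4\beta)$, the normal component of $\nabla w$ has length
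$$\tilde\rho\,e^{-\varphi}e^{\beta(\sigma-1)}\sqrt\sigma\ge e^2/4>1.$$
Otherwise $\eta\ge1/(4\beta)$ and $|\eta'|\ge c_\beta/\eps$. By \eqref{active}, the tangential component then has length at least $c_\beta\gamma-O(\eps)>1$.
\end{proof}

We next compute Hessians at admissible points. Define the \emph{normalized Hessian}
$$M=\frac{\cR^2}{He^{\beta(\sigma-1)}}\,D^2w,$$
and let
$$\Gamma(\sigma)=\sigma+\frac{e^{\beta(1-\sigma)}-1}{2\beta}.$$
The function $\Gamma$ is convex, $\Gamma(1)=1$, and $\Gamma\ge1/2$ on $[0,1]$.

Let $E$ be a subspace orthogonal to $\nabla\Theta$, $\nabla\rho$ and $\nabla\psi$ at $x$. The differentials of $\sigma$, $\varphi$ and $\cR$ vanish on $E$. If $\eta=0$, we get
\begin{equation}\label{exact}
M=-\tfrac12D^2\Theta+\cR^2\Big[\sigma D^2\rho+(\Gamma-\sigma)\frac{D^2\tilde\rho}{\tilde\rho}+(\Gamma+\sigma)D^2\varphi\Big]\qquad\text{on }E,
\end{equation}
and $D^2\varphi=-\gamma\varphi D^2\psi$ on $E$. If $\eta>0$, the bracket contains the additional term
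\begin{equation}\label{rim}
e^{\beta(1-\sigma)}\Big[-\eta\,\frac{D^2\tilde\rho}{\tilde\rho}+(|\eta'|-\eta)D^2\varphi\Big].
\end{equation}
Here $e^{\beta(1-\sigma)}\eta\le\Gamma-\sigma$ because $w\ge0$, and $\eta\le|\eta'|\le3/\eps$.

For $x\in\cW$, let $p$ be the type of $\pi(x)$, and put $z=x-\pi(x)$ and $\zeta=z/\cR$. Then $\sigma=|\zeta|^2$ and
\begin{equation}\label{distance}
-\tfrac12D^2\Theta=-\Pi_p+A^p_z+(A^p_z)^2(I-A^p_z)^{-1}.
\end{equation}
Suppose moreover that $|\varphi|\le1$. Using $\cR\nabla\sigma=2\zeta-2\sigma\nabla\cR$ and $G''=\beta G'$, we obtain
\begin{align}
M&=-\Pi_p-2\beta\,\zeta\otimes\zeta+\eps\,\mathcal E_1&&\text{on }\R^n,\label{full}\\
M&=-\Pi_p+A^p_z+\eps^2e^{4\varphi}\big[(A^p_\zeta)^2+\Gamma\mathcal H_p+(\Gamma+\sigma)D^2\varphi\big]+\eps^3\mathcal E_2&&\text{on }E.\label{fine}
\end{align}
The matrices $\mathcal E_1,\mathcal E_2$ are smooth functions of $(p,\zeta,\varphi,\nabla\varphi,D^2\varphi,\eps)$, up to $\eps=0$. They are the same functions for lower and upper barriers. In particular they are bounded and Lipschitz, uniformly in $\eps$.

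\section{The operator}

The following estimate is the core of the proof.

\begin{prop}\label{key}
For a suitable choice of $\beta,\gamma,\eps$ there is $c_\eps>0$ with the following property. Let $M$ be the normalized Hessian of a lower barrier at an admissible point $x$. Let $M'$ be that of an upper barrier at an admissible point $x'$. Denote by $\varphi\le0\le\varphi'$ the corresponding values of $\varphi$. Then, for all $\theta\ge0$,
$$\lambda_{\max}(M-\theta M')\ge c_\eps\big(\|M-\theta M'\|+|\varphi|+\theta\varphi'\big).$$
\end{prop}

\begin{proof}
Primes refer to the upper barrier at $x'$. We normalize $\rho=1$ separately at the two points, which does not change $M$ or $M'$. Let $E$ be the orthogonal complement of $\nabla\Theta,\nabla\rho,\nabla\psi$ at $x$, of the three corresponding vectors at $x'$, and of the vector $e_j$ given by Lemma \ref{exhaustion} for the branch $\psi'$. Take $V$ and $a$ from Lemma \ref{certificate} at $\pi(x)$. Put $\delta=\dist(p,p')$ if $x'\in\cW$, and $\delta=0$ otherwise.

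By Lemmas \ref{certificate} and \ref{exhaustion}, and since $|z|\le\eps$,
\begin{equation}\label{signs}
a\cdot D^2\varphi\ge c\gamma|\varphi|,\qquad a\cdot D^2\varphi'\le-c\gamma\varphi'.
\end{equation}
The quantities $M,M',\varphi,\varphi'$ are bounded in terms of $\eps$. So we are done whenever
\begin{equation}\label{easy}
\lambda_{\max}(M-\theta M')\ge c\eps^2(1+\theta).
\end{equation}

\medskip
\textbf{Step 1 -- Reduction to nearby types.}
We use \eqref{exact}--\eqref{distance}. We have $a\cdot\Pi_p=a\cdot A^p_z=0$, the last term of \eqref{distance} is nonnegative, and $a\cdot D^2\rho$ and $a\cdot D^2\tilde\rho$ are at least $c$ at $x$. Hence
\begin{equation}\label{low}
a\cdot M\ge c\eps^2(1+\gamma|\varphi|).
\end{equation}
This includes the case $\eta>0$, where $|\varphi|\ge2$, by the inequalities following \eqref{rim}.

If $x'\in\cW$, Lemma \ref{generic}(b) gives $a\cdot\Pi_{p'}\ge c\delta^2$. Also
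\begin{equation}\label{shape}
|a\cdot A^{p'}_{z'}|=|a\cdot(A^{p'}_{z'}-A^p_{z'})|\le C\delta|z'|,\qquad|z'|\le\cR'.
\end{equation}
If $x'\notin\cW$, then $|D^2\Theta|\le C\Theta\le C\cR'^2$ at $x'$. In both cases
\begin{equation}\label{up}
a\cdot M'\le-c\delta^2+\cR'^2(C_\beta-c\gamma\varphi').
\end{equation}
Since $\cR'\ge\eps$, \eqref{easy} holds unless $\gamma\varphi'\le C_\beta$. For $\gamma$ large we may thus assume $\varphi'\le1$, and then $x'\in\cW$.

Since $n\ge2k+8$, there is a unit vector $\nu_0\in E$ which is normal to $S$ at both $\pi(x)$ and $\pi(x')$. Both $M(\nu_0,\nu_0)$ and $M'(\nu_0,\nu_0)$ equal $-1+O(\eps)$. So \eqref{easy} holds if $\theta\ge2$. By \eqref{low} and \eqref{up} it then holds unless
$$c_\beta\le\theta\le2,\qquad\delta\le C_\beta\eps,\qquad\Phi:=|\varphi|+\varphi'\le C_\beta/\gamma\le1.$$
We assume these inequalities from now on. Set
$$L=\theta M'-M,\qquad\omega=\delta/\eps,\qquad\Delta=\omega+|1-\theta|+|\zeta-\zeta'|+\Phi.$$
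By \eqref{jets}, \eqref{full} and \eqref{fine},
\begin{align}
L&=(1-\theta)\Pi_p+2\beta(\zeta\otimes\zeta-\theta\,\zeta'\otimes\zeta')+O(\eps\Delta)&&\text{on }\R^n,\label{L1}\\
L&=\Pi_p-\theta\Pi_{p'}+A^p_{\theta z'-z}+O(\eps^2\Delta)&&\text{on }E.\label{L2}
\end{align}
In particular $\|L\|+|\varphi|+\theta\varphi'=O(\Delta)$. It therefore suffices to prove that $\lambda_{\max}(-L)\ge\eps^3\Delta$. We assume
\begin{equation}\label{contra}
L\ge-\eps^3\Delta\,I
\end{equation}
and show that $\Delta=O(\eps\Delta)$. For $\eps$ small this forces $\Delta=0$, and then $L=0$.

\medskip
\textbf{Step 2 -- The position in the cross section.}
On $V$ we have $\Pi_p=0$ and $\Pi_{p'}\ge0$. So \eqref{L2} and \eqref{contra} give $A^p_{z-\theta z'}\le O(\eps^2\Delta)$ on $V$. By Lemma \ref{certificate}, $\Pi_p(z-\theta z')=O(\eps^2\Delta)$. Also $\Pi_pz=z$ and $|z'-\Pi_pz'|\le C\delta\eps$. Hence $z-\theta z'=O(\eps^2\Delta)$, and so
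\begin{equation}\label{zeta}
|\zeta-\theta\zeta'|\le C\Phi+O(\eps\Delta).
\end{equation}
It remains to prove that $\omega+|1-\theta|+\Phi=O(\eps\Delta)$.

Testing \eqref{L1} on $\nu_0$ gives $1-\theta\ge-O(\eps\Delta)$. If $\theta\le1$ and $\zeta'\ne0$, testing it on $\zeta'/|\zeta'|$ and using \eqref{zeta} gives
$$(1-\theta)(2\beta\theta\sigma'-1)\le C\beta\Phi+O(\eps\Delta).$$
Thus one of the following holds:
\begin{equation}\label{cases}
\text{(i)}\quad|1-\theta|\le C\beta\Phi+O(\eps\Delta);\qquad\qquad\text{(ii)}\quad\theta\le1\ \text{ and }\ \theta\sigma'\le1/\beta.
\end{equation}

\medskip
\textbf{Step 3 -- The tilt of the tangent plane.}
On $Y_p$ we have $\Pi_p\Pi_{p'}=\Pi_{p'}+O(\delta^2)$. The space $V$ has codimension at most $8$ in $Y_p$, and $E$ has codimension at most $7$. So Lemma \ref{generic}(b) provides unit vectors $v\in V$ and $\nu\in E$ with $\Pi_p\nu=\nu$ and $|\Pi_{p'}v\cdot\nu|\ge c\delta$. By \eqref{L2} and \eqref{L1},
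$$|L(v,\nu)|\ge c\theta\eps\omega-O(\eps^2\Delta),\qquad L(\nu,\nu)\le|1-\theta|+O(\eps\Delta).$$
Test \eqref{contra} on $v\pm\ell\eps\nu$, where $\ell$ is a constant to be chosen. Since \eqref{contra} also implies $a\cdot L\ge cL(v,v)-O(\eps^3\Delta)$, we obtain
\begin{equation}\label{tilt}
\eps^{-2}\,a\cdot L\ge c\ell\theta\omega-C\ell^2|1-\theta|-O(\eps\Delta).
\end{equation}

\medskip
\textbf{Step 4 -- Conclusion.}
We bound $a\cdot L$ from above by \eqref{fine}. The terms outside the brackets contribute at most $C\theta\eps^2\omega$, by \eqref{shape}. Inside the brackets we use \eqref{signs} for the terms containing $D^2\varphi$ and $D^2\varphi'$. In the other terms we replace $p'$ by $p$, $\zeta$ by $\theta\zeta'$, and the exponentials by $1$. By \eqref{zeta} this costs $C_\beta\Phi+O(\eps\Delta)$. With $\mu=a\cdot\mathcal H_p\in[c,C]$ we find
$$\eps^{-2}\,a\cdot L\le C\theta\omega+C|1-\theta|+\mu\big(\theta\Gamma(\sigma')-\Gamma(\theta^2\sigma')\big)+(C_\beta-c_\beta\gamma)\Phi+O(\eps\Delta).$$
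Combine this with \eqref{tilt}, taking $\ell$ large but independent of $\beta$ and $\gamma$:
\begin{equation}\label{final}
\theta\omega+(c_\beta\gamma-C_\beta)\Phi+\mu\big(\Gamma(\theta^2\sigma')-\theta\Gamma(\sigma')\big)\le C_*|1-\theta|+O(\eps\Delta).
\end{equation}
The constant $C_*$ does not depend on $\beta$ or $\gamma$.

In case (ii) of \eqref{cases} we have $\theta^2\sigma'\le\min\{\sigma',1/\beta\}$. For $\beta$ large, $\Gamma$ is decreasing and larger than $1$ on $[0,1/\beta]$. By convexity $\Gamma(\sigma')\le\Gamma(\theta^2\sigma')$, and therefore
$$\Gamma(\theta^2\sigma')-\theta\Gamma(\sigma')\ge(1-\theta)\,\Gamma(1/\beta).$$
Since $\Gamma(1/\beta)\to\infty$, we can fix $\beta$ so that $\mu\Gamma(1/\beta)\ge C_*+1$ for all $\mu\ge c$. In case (i), the term containing $\mu$ and the term $C_*|1-\theta|$ are both bounded in absolute value by $C_\beta\Phi+O(\eps\Delta)$.

We now fix $\gamma$ large. In either case \eqref{final} gives $\omega+|1-\theta|+\Phi=O(\eps\Delta)$, as required.
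\end{proof}

We fix $\beta$ and $\gamma$, and then $\eps$ small enough for Sections 4--6. Apply Lemma \ref{extension} to the pairs $(M,|\varphi|)$ and $(M',\varphi')$. We obtain a uniformly elliptic operator $\cF$, positively homogeneous of degree one. At admissible points, in the original variables, it satisfies
\begin{equation}\label{operator}
\begin{aligned}
\cF(D^2w)&>0&&\text{for lower barriers with }t>0,\\
\cF(D^2w)&\le-c_\eps\varphi/\rho&&\text{for upper barriers},\\
\cF(D^2U[0])&=0.
\end{aligned}
\end{equation}
The last line holds because $U[0]$ is both a lower and an upper barrier.

\section{Proof of the main theorems}

Let
$$\mathcal T=K\cup\{x\in Q_2\setminus K:\ \Theta\le\eps^2\rho^2\}.$$
This is a closed set. Choose $\phi\in C^\infty(\R^n)$ which is positive outside $\mathcal T$ and vanishes to infinite order on $\mathcal T$. In $\overline B$ define
$$u=U[0]^+-\phi,\qquad f=\cF(-D^2\phi),$$
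with $u=0$ on $K$. The function $f$ is Lipschitz and vanishes on $\mathcal T$. An admissible point of an upper barrier lies within distance $C\rho\varphi$ of $\mathcal T$. After multiplying $\phi$ by a small constant, we therefore have $\|f\|_\infty\le\eps$ and, by \eqref{operator},
\begin{equation}\label{strict}
\cF(D^2w)<\min\{f,0\}\qquad\text{at admissible points of upper barriers with }t>0.
\end{equation}

\subsection{Proof of Theorem \ref{main}}

\

\textbf{Step 1 -- $u$ is a solution satisfying (2) and (3).}
In the tube, $U[0]$ has bounded gradient and is comparable to $\eps\rho-\sqrt\Theta$. This in turn is comparable to the distance from the boundary of the tube. Also $u^+\le C\eps\dist(\cdot,K)$. So $u$ is Lipschitz and (2) holds.

The free boundary is the union of $K$ and the smooth hypersurface $\{\Theta=\eps^2\rho^2\}\cap B$. The part of this hypersurface over $X(s_I\cV_0)$ has area comparable to $r^{|I|(n-1)}$, with constants depending on $\eps$. Since $Nr^{n-1}>1$, we get (3).

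The equation holds classically in both phases. On the smooth part of $F(u)$ we have $u_\nu^-=0$, and $u_\nu^+=1$ by Lemma \ref{slope}.

Now let $x_0\in K$. A test function touching $u$ from below at $x_0$ has $w_\nu^+\le C\eps<1$. We claim that no test function touches $u$ from above at $x_0$. There is $\tau$ with $h(\tau)=0$ and $\mathbf c(\tau,\rho)\to x_0$ as $\rho\to0$. Its leaf satisfies
$$\big|X(\tau,y)-x_0-(y,P(y)/|y|)\big|\le\big(C/R+\sup_{\cM_0}|\xi|\big)|y|,$$
where $C$ depends only on $P$. For each unit vector $e$, the function $e\cdot(y,P(y))$ has mean zero on the unit sphere and does not vanish identically. Its maximum is therefore at least a positive constant depending only on $P$. Since $R$ is large and $\xi$ is small, the leaf approaches $x_0$ nontangentially inside every half-space with $x_0$ on its boundary. As $u>0$ on the leaf, the claim follows. Hence $u$ is a viscosity solution.

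\medskip
\textbf{Step 2 -- Sweeping from below.}
Let $v\in C(\overline B)$ be a supersolution with $v=u$ on $\p B$. We show that $v\ge u$.

The set $\{v<-\phi\}$ is contained in $\Omega^-(v)$, and $-\phi$ is a smooth solution of the equation. By comparison this set is empty. In particular $v\ge0$ on $\mathcal T\cap\overline B$.

For $t>0$ let $A_t=\{\underline w_t\ge0\}\cap\overline B$. These are compact subsets of $\{u>0\}$. They decrease with $t$, they are empty for large $t$, and $\underline w_t<u$ on $A_t$. We claim that $\underline w_t<v$ on $A_t$ for every $t>0$.

Otherwise, by compactness, there is a largest $t$ for which this fails. For this $t$ we have $v\ge\underline w_t^+$ in the tube, with equality at some $x\in A_t$. The point $x$ is not on $\p B$, because $\underline w_t<u$ on $A_t$. Let $w$ be a barrier active at $x$. Then $w^+$ touches $v$ from below at $x$, and $f(x)=0$. If $w(x)>0$ this contradicts \eqref{operator}. If $w(x)=0$ it contradicts Lemmas \ref{touch}(a) and \ref{slope}.

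Letting $t\to0$ gives $v\ge U[0]$ in the tube. Hence $v\ge u$.

\medskip
\textbf{Step 3 -- Sweeping from above.}
Let $v\in C(\overline B)$ be a solution with $v=u$ on $\p B$, and let $A=\overline{\{v>0\}}$. By Lemma \ref{exhaustion}, $\overline w_t(x)\to+\infty$ as $x\to K$, uniformly for $t$ bounded away from zero. We set $\overline w_t=+\infty$ on $K$. We claim that $v<\overline w_t$ on $A$ for every $t>0$.

This is true for large $t$. If it ever fails, there is a largest $t$ for which it does. Then $v\le\overline w_t^+$ in $\overline B$, and $v(x)=\overline w_t(x)\ge0$ at some $x\in A\setminus K$. The point $x$ is not on $\p B$, because $A\cap\p B\subset\{u\ge0\}\subset\mathcal T$, and $\overline w_t>u$ on $\mathcal T$.

We check that $x$ is admissible. Suppose that $\varphi(x)>\log(1/\eps)$. Then $\sigma(x)\le C\eps^2$, and so
$$v(x)\ge c_\beta\,\eps\rho(x)e^{\varphi(x)}.$$
Let $\mathcal O$ be the component of $B\cap\{\overline\psi<\overline\psi(x)+1\}$ containing $x$. Its diameter is at most $C\rho(x)$. On $\p\mathcal O\cap B$ we have $\varphi\le\varphi(x)/2$, and on $\p B$ we have $v\le\eps\rho$. The maximum principle in $\mathcal O\cap\{v>0\}$, with $\lambda=1$ and $\|f\|_\infty\le\eps$, gives
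$$v(x)\le C\eps\rho(x)e^{\varphi(x)/2}+C\eps\rho(x)^2.$$
Here $C$ does not depend on $\Lambda$. Thus $\eps^{-1/2}\le C_\beta$, which is false for $\eps$ small.

So $x$ is admissible for an active upper barrier $w$, and $w^+$ touches $v$ from above at $x$. If $w(x)>0$ this contradicts \eqref{strict}. If $w(x)=0$, then $x\in F(v)$, and $D^2w(x)$ has a negative eigenvalue by \eqref{strict}. This contradicts Lemmas \ref{touch}(b) and \ref{slope}, and the claim is proved.

Letting $t\to0$ gives $v^+\le u^+$ off $K$, and hence everywhere by continuity. By Step 2, $v^+=u^+$ and $v=u$ on $\mathcal T\cap\overline B$. In $B\setminus\mathcal T$, both $v$ and the smooth function $-\phi$ solve the equation, with the same boundary values. Therefore $v=u$. \qed

\subsection{Proof of Theorem \ref{main2}}
Steps 1 and 2 above remain valid with $\phi\equiv0$ and $f\equiv0$. They show that $u^+=U[0]^+$ is a viscosity solution, and that it lies below every supersolution with the same boundary values. \qed

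\end{document}
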